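\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{rem}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\Pp}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}

\begin{document}
\title{Convergent normal forms in higher CR codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Chern--Moser normal form of a real-analytic Levi nondegenerate
hypersurface always converges. In higher codimension there are formal normal
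forms, but convergence has been known only under additional hypotheses. For
every nondegenerate Levi form, of any CR dimension $n$ and codimension $d$, we
construct a normal form given by linear conditions, and we prove that all
normalizing transformations of a real-analytic manifold converge. The type of
the Levi form may vary arbitrarily near the reference point. For $d=1$ we
recover the normal form of Chern and Moser. The basic estimate is proved on the
free CR quadric of codimension $n^2$, of which every model is a quotient.
\end{abstract}

\maketitle

\section{Introduction}

Chern and Moser \cite{CM} proved that every real-analytic Levi nondegenerate
hypersurface can be brought to a normal form by a local biholomorphism. The
defining series then satisfies an explicit list of linear conditions, and the
normalizing map is unique up to finitely many parameters. The formal part of
their theorem is linear algebra at the model quadric. Convergence is the
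harder part, and they derived it from the ordinary differential equation of
the chains.

For generic submanifolds of CR dimension $n$ and codimension $d>1$, the formal
part was established by Beloshapka \cite{B89,B90}. Whether a \emph{convergent}
normal form exists in general has remained open. The chains now have
dimension $d$, and the analogue of their equation is an overdetermined system.
Moreover, the type of the Levi form usually changes from point to point.
The hyperbolic and elliptic manifolds with $n=d=2$ were treated by
Loboda \cite{Lo} and by Ezhov and Schmalz \cite{ES}. The work closest to ours
is that of Lamel and Stolovitch \cite{LS}. They construct a formal normal form
for all $n$ and $d$ and prove that a partial normalization converges. They
prove convergence of the full normalization under an extra condition on the
formal normal form, which is automatic for $d=1$. More recently, Olver,
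Sabzevari and Valiquette \cite{OSV} obtained a general convergence theorem for
pseudo-group actions, under nonsingularity assumptions on the submanifold.

In this paper we solve the problem, assuming only that the Levi form is
nondegenerate at the reference point. We define a linear space of normal forms
(Definition~\ref{df:normal}), show that each manifold has a finite-dimensional
family of formal normalizations (Theorem~\ref{thm:formal}), and prove that
for a real-analytic manifold all of them converge (Theorem~\ref{thm:main}).
For $d>1$ our conditions differ from those of \cite{B90,LS}, and we make no
claim about the convergence of those normal forms.

Schmalz and Slov\'ak \cite{SS} studied free CR
distributions. They observed that in the maximal codimension $n^2$ there is
only one Levi form, whose target is the space of all Hermitian matrices. A
single algebraic model therefore governs all these manifolds, and their
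curvature can be normalized by a co-closedness condition. We use the free
model in a different role. Every nondegenerate Levi form is a linear quotient
of the free one, so the linearized normalization equations of any quadric can
be estimated on the free quadric, where the estimate is elementary. This
requires no information about the Levi type. We then impose co-closedness on
three combinations of Taylor coefficients, one after another.

Several other ingredients are borrowed. The linear equations go back to
\cite{B89}, and Fischer products and the partial normalization are used in
\cite{LS}. Recovering lost derivatives from the growth of the linearized
operator is Stolovitch's method of big denominators \cite{St}. We apply it
with a separate order for each unknown and each equation, as Douglis and
Nirenberg \cite{DN} did for elliptic systems. What is new is the choice of the
conditions, together with an exact count of the derivatives in the nonlinear
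equations (Lemma~\ref{lem:count}).

\section{The quadric models and the normal form}

Let $(z,w)$ be coordinates on $\C^n\times\C^d$, with $w=u+iv$. We fix
Hermitian forms
$$
Q_j(z,\bar z)=\sum_{a,b}Q^j_{ab}z_a\bar z_b,\qquad j=1,\dots,d,
$$
and regard $Q=(Q_1,\dots,Q_d)$ as a bilinear map of $z$ and $\bar z$. We assume
that $Q$ is \emph{nondegenerate}: the $Q_j$ are linearly independent, and
$Q(x,\cdot)=0$ implies $x=0$. After a real linear change of $w$ we may also
assume that
\begin{equation}\label{orth}
\sum_{a,b}Q^j_{ab}\overline{Q^k_{ab}}=\delta_{jk}.
\end{equation}

We give $z,\bar z$ weight $1$ and $w,u$ weight $2$. Let $\F$ be the space of
real formal series $\Phi(z,\bar z,u)$, with values in $\R^d$, all of whose terms
have weight at least $3$. Every germ of a real-analytic generic submanifold
with Levi form $Q$ can be written as
$$
M_\Phi:\quad v=Q(z,\bar z)+\Phi(z,\bar z,u)
$$
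with a convergent $\Phi\in\F$. We write $\Phi_{ab}$ for the part of degree $a$
in $z$ and degree $b$ in $\bar z$. A bar over a holomorphic series conjugates
its coefficients.

\subsection{The free quadric and the basic estimate}

The \emph{Fischer product} on polynomials in $z,\bar z,u$ is the Hermitian
product in which the monomials $x^\alpha$ are orthogonal and
$\|x^\alpha\|^2=\alpha!$. It is invariant under unitary changes of the
variables, and multiplication by a variable is adjoint to differentiation. For
vector-valued polynomials we sum over the components. Orthogonality always
refers to the real part of this product.

If $h$ is homogeneous of degree $k$ in $u$, we put $|h|=\|h\|/\sqrt{k!}$. For
scalar polynomials in $u$ alone this is the Bombieri norm \cite{BBEM}, that is,
the Euclidean norm of the associated symmetric tensor. Hence
\begin{equation}\label{bomb}
|hh'|\le|h|\,|h'|,\qquad |\partial h/\partial u_j|\le k|h|,\qquad
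\sup_{\|u\|\le1}|h(u)|\le|h|.
\end{equation}

The linear theory is governed by the operator
$$
\De=\sum_{j=1}^dQ_j(z,\bar z)\frac{\partial}{\partial u_j}.
$$
It preserves weights and commutes with conjugation. On the free quadric of
\cite{SS}, the variable $u$ is a Hermitian matrix $U=(U_{ab})$, the Levi form is
$(z_a\bar z_b)$, and the operator is $\sum z_a\bar z_b\,\partial/\partial
U_{ab}$. Our quadric is the quotient of the free one by the linear map
$$
\pi\colon\C^{n\times n}\to\C^d,\qquad \pi(U)_j=\sum_{a,b}Q^j_{ab}U_{ab}.
$$

\begin{lem}\label{lem:free}
If $h(u)$ is a homogeneous polynomial of degree $k>2n^2$, then
$$
|\De^3h|\ge\tfrac29\,(k/n)^3\,|h|.
$$
\end{lem}

\begin{proof}
By \eqref{orth}, $\pi$ is a coordinate projection in suitable unitary
coordinates. So pulling back by $\pi$ preserves the Fischer norm. Put
$\tilde h=h\circ\pi$. The coefficient of $z_a^3\bar z_b^3$ in $\De^3h$ is
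$(\sum_jQ^j_{ab}\,\partial/\partial u_j)^3h$, and its pullback is
$\partial^3\tilde h/\partial U_{ab}^3$. Writing $\tilde h=\sum h_\alpha
U^\alpha$, we obtain
$$
\|\De^3h\|^2\ge\sum_{a,b}\Big\|\frac{\partial^3\tilde h}{\partial
U_{ab}^3}\Big\|^2
=\sum_\alpha|h_\alpha|^2\alpha!\sum_{a,b}\alpha_{ab}(\alpha_{ab}-1)(\alpha_{ab}-2).
$$
Every $\alpha$ has an entry $\alpha_{ab}\ge k/n^2>2$, and
$t(t-1)(t-2)\ge\frac29t^3$ for $t\ge3$. Thus
$\|\De^3h\|^2\ge\frac29(k/n^2)^3\|h\|^2$. Divide by $(k-3)!$ and use
$k(k-1)(k-2)\ge\frac29k^3$.
\end{proof}

Below, $C$ denotes constants that depend only on $Q$.

\begin{lem}\label{lem:vector}
Let $p(u)$ and $c(u)$ be homogeneous polynomials of degree $k>2n^2$, with
values in $\C^n$ and $\C^{n\times n}$ respectively. Then
$$
k^2|p|\le C\,|\De^2Q(z,\bar p)|,\qquad k|c|\le C\,|\De Q(cz,\bar z)|.
$$
\end{lem}

\begin{proof}
Let $\partial$ be one of $\partial/\partial z_a$, $\partial/\partial\bar z_b$.
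The commutator $[\partial,\De]$ is a first order operator in $u$ which commutes
with $\De$. Therefore
\begin{equation}\label{comm}
\De^{m+1}\partial h=\big(\De\,\partial-m[\partial,\De]\big)\De^mh.
\end{equation}
On polynomials of bounded degree in $z,\bar z$ and of degree at most $k$ in
$u$, the operator in parentheses has norm at most $Ck$ for $m\le2$, by
\eqref{bomb}.

Let $e_a$ be the standard basis of $\C^n$. Applying \eqref{comm} once to
$Q(z,\bar p)$ and twice to $Q(cz,\bar z)$ gives
$$
|\De^3Q(e_a,\bar p)|\le Ck\,|\De^2Q(z,\bar p)|,\qquad
|\De^3Q(ce_a,e_b)|\le Ck^2|\De Q(cz,\bar z)|.
$$
By Lemma~\ref{lem:free}, the left hand sides dominate $k^3|Q(e_a,\bar p)|$ and
$k^3|Q(ce_a,e_b)|$ up to a constant. Since $Q$ has no kernel, the entries of
$\bar p$ and $c$ are fixed linear combinations of the components of
$Q(e_a,\bar p)$ and $Q(ce_a,e_b)$.
\end{proof}

\subsection{General facts on formal normalizations}

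Let $\G$ be the group of formal maps
$$
H=(z+f(z,w),\,w+g(z,w)),
$$
where $f$ has weight at least $2$ and $g$ has weight at least $3$. Comparing
terms of weights $1$ and $2$ shows that every formal equivalence
$M_{\Phi'}\to M_\Phi$ is an element of $\G$ followed by a linear automorphism
of the quadric $M_0$.

For $H\in\G$ we define $H^*\Phi\in\F$ by $H^{-1}(M_\Phi)=M_{H^*\Phi}$. We say
that a pair $(f,g)$ has weight $m$ if $f$ has weight $m-1$ and $g$ has weight
$m$. Denote parts of weight $m$ by a superscript $(m)$. Substituting $H$ into
the equation of $M_\Phi$ gives
\begin{equation}\label{homol}
(H^*\Phi)^{(m)}=\Phi^{(m)}-L(f,g)^{(m)}+\cdots,
\end{equation}
where the dots depend only on $\Phi$ and on the parts of $(f,g)$ of lower
weight. Here
\begin{align*}
L(f,g)&=\big(\Im g-2\Re Q(f,\bar z)\big)\big|_{w=u+iQ}\\
&=\tfrac1{2i}\big(e^{i\De}g-e^{-i\De}\bar g\big)-e^{i\De}Q(f,\bar z)
-e^{-i\De}Q(z,\bar f),
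\end{align*}
and in the second line $f$ and $g$ are evaluated at $(z,u)$. The kernel of $L$
is the positive part of the symmetry algebra of $M_0$.

The \emph{data} of $(f,g)$, or of $H$, are the triple $y=(p,q,c)$ given by
$$
p(u)=f(0,u),\qquad q(u)=\Re g(0,u),\qquad c(u)=f_z(0,u).
$$
They satisfy $p(0)=0$, $c(0)=0$ and $q=O(|u|^2)$. Let $Y$ be the real space of
all such formal triples, graded by the weight of $(f,g)$. Thus data of odd
weight $2k+1$ consist of $p$ of degree $k$. Data of even weight $2k$ consist
of $q$ of degree $k$ and $c$ of degree $k-1$.

The map $K\colon x\mapsto Q(x,\cdot)$ is injective. Let
$\kappa=(K^*K)^{-1}K^*$ be its orthogonal left inverse. We apply $\kappa$ to
$\C^d$-valued expressions that are linear in $\bar z$, so that
$\kappa Q(x,\bar z)=x$. The space of \emph{partially normal} series is
$$
\Pp=\{\Phi\in\F:\ \Phi_{a0}=0\text{ for }a\ge0,\ \
\kappa\Phi_{a1}=0\text{ for }a\ge2\}.
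$$

Let $f_a,g_a$ be the parts of degree $a$ in $z$. The components of $L=L(f,g)$
that enter the definition of $\Pp$ are
\begin{gather*}
L_{00}=\Im g_0,\qquad L_{10}=\tfrac1{2i}g_1-Q(z,\bar p),\qquad
L_{a0}=\tfrac1{2i}g_a\quad(a\ge2),\\
L_{21}=\tfrac12\De g_1+i\De Q(z,\bar p)-Q(f_2,\bar z),\qquad
L_{a1}=\tfrac12\De g_{a-1}-Q(f_a,\bar z)\quad(a\ge3).
\end{gather*}
Solving successively for $\Im g_0$, the $g_a$ with $a\ge1$, and the $f_a$ with
$a\ge2$, we find:
\begin{equation}\label{partial}
\parbox{0.85\textwidth}{for every $\Psi\in\F$ and $y\in Y$ there is exactly one
pair $(f,g)$ with data $y$ such that $\Psi-L(f,g)\in\Pp$.}
\end{equation}

For $\Psi=0$, write $L_0y\in\Pp$ for the resulting series $L(f,g)$. In this
case
$$
g=q+2iQ(z,\bar p),\qquad f=p+cz+f_2,\qquad f_2=2i\kappa\De Q(z,\bar p).
$$
With $P=Q(cz,\bar z)$, we get
\begin{equation}\label{L0}
L_0y=(\sin\De)q-2\Re\big(e^{i\De}P\big)
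+2\Re\big(2i(\sin\De)Q(z,\bar p)-e^{i\De}Q(f_2,\bar z)\big).
\end{equation}
In particular, the components of $L=L_0y$ include
\begin{gather*}
L_{11}=\De q-P-\bar P,\qquad L_{22}=-i\De(P-\bar P),\qquad
L_{33}=-\tfrac16\De^3q+\tfrac12\De^2(P+\bar P),\\
L_{21}=2i\De Q(z,\bar p)-Q(f_2,\bar z),\qquad L_{32}=-i\De Q(f_2,\bar z).
\end{gather*}

\subsection{The normal form}

We use the following combinations of these five components:
\begin{align*}
R_1\Phi&=\big(\Phi_{32}-i\De\Phi_{21},\ 2\Phi_{33}+\De^2\Phi_{11}\big),\\
R_2\Phi&=\De\Phi_{11}-i\Phi_{22},\\
R_3\Phi&=(\Phi_{21},\Phi_{11}).
\end{align*}
They are chosen so that the linearized equations become triangular:
\begin{equation}\label{triang}
R_1L_0y=\big(2\De^2Q(z,\bar p),\ \tfrac23\De^3q\big),\qquad
R_2L_0y=\De^2q-2\De Q(cz,\bar z).
\end{equation}
Put $Y_0=Y$ and
$$
Y_j=\{y\in Y_{j-1}:R_jL_0y=0\},\qquad j=1,2,3.
$$

\begin{df}\label{df:normal}
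A series $\Phi\in\F$ is in \emph{normal form} if $\Phi\in\Pp$ and, in every
weight,
$$
R_j\Phi\perp R_jL_0(Y_{j-1}),\qquad j=1,2,3.
$$
We denote the space of such series by $\N$.
\end{df}

These are linear conditions which depend only on $Q$. In terms of Fischer
adjoints they are co-closedness conditions. For instance, the second half of
the first one reads $(\De^*)^3(2\Phi_{33}+\De^2\Phi_{11})=0$.

\begin{lem}\label{lem:split}
We have $Y_3=\ker L_0$ and $\Pp=\N\oplus L_0(Y)$. In all weights
$m>4n^2+2$, the space $Y_1$ consists of the triples $(0,0,c)$, and $Y_2=0$.
\end{lem}

\begin{proof}
The last claim follows from \eqref{triang} and Lemmas~\ref{lem:free}
and~\ref{lem:vector}, because $p$, $q$ and $c$ then have degree greater than
$2n^2$.

Let $y\in Y_3$. By \eqref{triang} we have $\De^2Q(z,\bar p)=0$, $\De^3q=0$ and
$2\De^2P=\De^3q=0$. By the definition of the $R_j$, the components $L_{11}$,
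$L_{21}$, $L_{22}$ and $L_{32}$ vanish. In particular $\De Q(f_2,\bar z)=0$.
Hence all remaining terms of \eqref{L0} vanish too, and $L_0y=0$. The
converse inclusion is clear.

Now let $\Phi\in\Pp$ be homogeneous. For $j=1,2,3$ in turn, subtract $L_0y$
with $y\in Y_{j-1}$ chosen so that the $j$-th orthogonality condition holds.
This does not change $R_i\Phi$ for $i<j$, so the final result lies in $\N$.
Finally, suppose that $L_0y\in\N$ is homogeneous. If $y\in Y_{j-1}$, then
$R_jL_0y$ is orthogonal to itself, and so $y\in Y_j$. Thus $y\in Y_3$ and
$L_0y=0$.
\end{proof}

So the third condition in Definition~\ref{df:normal} concerns only finitely
many weights. Also, the space $\mathfrak a=\ker L_0$ has finite dimension. By
\eqref{partial} it is isomorphic to $\ker L$, so this recovers the finiteness
theorem of \cite{B89}. Let $Y'$ be the orthogonal complement of $\mathfrak a$
in $Y$, taken in each weight.

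\begin{thm}\label{thm:formal}
For every $\Phi\in\F$ and $\sigma\in\mathfrak a$ there is exactly one $H\in\G$
whose data lie in $\sigma+Y'$ and for which $H^*\Phi\in\N$.
\end{thm}

\begin{proof}
Suppose that $H$ has been determined in the weights below $m$. By
\eqref{homol} and \eqref{partial}, for each choice of $y^{(m)}$ the requirement
$(H^*\Phi)^{(m)}\in\Pp$ fixes the rest of $(f,g)^{(m)}$. It gives
$(H^*\Phi)^{(m)}=\Psi-L_0y^{(m)}$ with a known $\Psi\in\Pp$. By
Lemma~\ref{lem:split}, exactly one $y^{(m)}\in\sigma^{(m)}+Y'$ puts this
expression in $\N$.
\end{proof}

We call $\sigma$ the \emph{parameter} of the normalization $H$.

\section{Convergence of the normalizations}

From now on $\Phi$ is convergent. For real $\eps\ne0$ put
$$
\Phi_\eps(z,\bar z,u)=\eps^{-2}\Phi(\eps z,\eps\bar z,\eps^2u).
$$
This is analytic in $(\eps,z,\bar z,u)$ near the origin, and $\Phi_0=0$.

The plan is as follows. For arbitrary convergent data we first achieve the
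partial normalization by a convergent map, and we record how many derivatives
of the data enter each coefficient. We then solve the remaining conditions for
the data.

\subsection{The structure equation along a transversal submanifold}

Given $\eps$ and data $y=(p,q,c)$, we collect the relevant functions of $u$ in
the vector
$$
\eta(u)=\big(\eps,\,u,\,p,\,\bar p,\,q,\,Dp,\,D\bar p,\,Dq,\,c,\,\bar c\big),
$$
where $D$ is the derivative in $u$. When we speak of a holomorphic function of
$\eta$, the entries of $\eta$ are treated as independent variables near $0$.

\begin{lem}\label{lem:count}
Let $y\in Y$ be convergent, and let $\eps$ and $Dp(0)$ be small enough. Then
there is a convergent map $H_{\eps,y}\in\G$ with data $y$ such that
$\Psi=H_{\eps,y}^*\Phi_\eps$ lies in $\Pp$. It depends analytically on $\eps$
and on any analytic parameters in $y$, and $H_{0,0}=\id$. For $a,b\ge1$ and
$m=\min(a,b)$,
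\begin{equation}\label{count}
\Psi_{ab}=\Pi_{ab}\big(\eta,D\eta,\dots,D^{m-1}\eta\big).
\end{equation}
Here $\Pi_{ab}$ is holomorphic in $\eta$, polynomial in the other arguments, and
independent of $y$.
\end{lem}

\begin{proof}
Replace $\bar z,\bar w$ by independent variables $\chi,\tau$, and write the
complexification of $M_{\Phi_\eps}$ as $w=\Theta(z,\chi,\tau)$. The function
$\Theta$ is holomorphic also in $\eps$. It equals $\tau+2iQ(z,\chi)$ plus terms
of weight at least $3$, which vanish for $\eps=0$. The reality of the manifold
is expressed by
\begin{equation}\label{real}
\Theta\big(z,\chi,\bar\Theta(\chi,z,w)\big)=w.
\end{equation}

The data define a parametrized submanifold of $M_{\Phi_\eps}$,
$$
\Ga(u)=(p(u),\gamma(u)),\qquad
\gamma=u+q+i(Q+\Phi_\eps)(p,\bar p,u+q).
$$
Thus $\gamma=\Theta(p,\bar\Ga)$ and $\bar\gamma=\bar\Theta(\bar p,\Ga)$.
Both $\Ga$ and $D\Ga$ are holomorphic functions of $\eta$, and so are their
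conjugates. Let $F(z,w)=(I+c(w))z+O(|z|^2)$ be a convergent series, to be
chosen below, and put
\begin{equation}\label{ansatz}
H(z,w)=\big(X,\ \Theta(X,\bar\Ga(w))\big),\qquad X=p(w)+F(z,w).
\end{equation}
Then $H\in\G$. Since $H(0,u)=\Ga(u)$, the data of $H$ are $y$.

Let $v=\varphi(z,\bar z,u)$ be the equation of $H^{-1}(M_{\Phi_\eps})$, so that
$\varphi=Q+\Psi$. Put
$$
w=u+i\varphi(z,\chi,u),\qquad\tau=u-i\varphi(z,\chi,u),\qquad
\zeta=\bar p(\tau)+\bar F(\chi,\tau).
$$
The fact that $H$ maps one manifold to the other reads
$$
\Theta(X,\bar\Ga(w))=\Theta\big(X,\zeta,\bar\Theta(\zeta,\Ga(\tau))\big).
$$
We subtract $\Theta(X,\bar\Ga(\tau))$ from both sides. This term is the value
of the right hand side at $\zeta=\bar p(\tau)$.

To factor the new right hand side, consider
$$
\Theta\big(X,\zeta,\bar\Theta(\zeta,A)\big)
-\Theta\big(X,\zeta_0,\bar\Theta(\zeta_0,A)\big),\qquad
A=(A',A'')\in\C^n\times\C^d.
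$$
It vanishes for $\zeta=\zeta_0$, and by \eqref{real} it vanishes for $X=A'$.
So it equals $B(X-A',\zeta-\zeta_0)$, where the bilinear map $B$ depends
holomorphically on $(\eps,X,\zeta,\zeta_0,A)$. We take for $B$ the integral of
the mixed second derivative in $X$ and $\zeta$ over the two segments. Then
$B=2iQ$ for $\eps=0$. We have obtained
$$
\Theta(X,\bar\Ga(w))-\Theta(X,\bar\Ga(\tau))
=B\big(F(z,w)+p(w)-p(\tau),\ \bar F(\chi,\tau)\big),
$$
with $B$ evaluated at $\zeta_0=\bar p(\tau)$ and $A=\Ga(\tau)$.

Now integrate along the segment $u_t=u+i(2t-1)\varphi$, $0\le t\le1$, which
joins $\tau$ to $w$. Since $w-\tau=2i\varphi$, this gives the structure
equation
\begin{equation}\label{struct}
\varphi=(2iS)^{-1}B\big(F(z,w),\bar F(\chi,\tau)\big),
\end{equation}
where $S$ is the $d\times d$ matrix
$$
S=\int_0^1\Big(\Theta_{(\chi,\tau)}\big(X,\bar\Ga(u_t)\big)D\bar\Ga(u_t)
-B\big(Dp(u_t)\,\cdot\,,\bar F(\chi,\tau)\big)\Big)\,dt.
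$$
This matrix is close to the identity. In particular $\varphi$ vanishes for $z=0$
and for $\chi=0$, which is the first condition defining $\Pp$.

Next we choose $F$. For $\chi=0$ we have $w=\tau=u_t=u$. So the part of
\eqref{struct} that is linear in $\chi$ gives
$$
\kappa\,\varphi_\chi(z,0,u)=\Lambda\big(F(z,u);\eta(u)\big).
$$
Here $\Lambda(Z;\eta)$ is a holomorphic germ that does not depend on $y$ or
$F$. It satisfies $\Lambda(0;\eta)=0$, and $\Lambda(Z;\eta)=Z$ when all entries
of $\eta$ other than $u$ vanish. By the implicit function theorem, the equation
$$
\Lambda(\mathbf F;\eta)=\Lambda_Z(0;\eta)(I+c)z
$$
has a holomorphic solution $\mathbf F(z;\eta)=(I+c)z+O(|z|^2)$. We set
$$
F(z,w)=\mathbf F(z;\eta(w)).
$$
Then $\kappa\varphi_\chi(z,0,u)$ is linear in $z$, and so $\Psi\in\Pp$. This
defines $H_{\eps,y}$. Its analytic dependence and the equality $H_{0,0}=\id$
are clear from the construction.

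It remains to prove \eqref{count}. With this choice of $F$, the right hand side
of \eqref{struct} is built from holomorphic functions of $z$, $\chi$ and the
values $\eta(u+is\varphi)$, $-1\le s\le1$, and one integration over $s$. Insert
the Taylor series
$$
\eta(u+is\varphi)=\eta(u)+\sum_{\ell\ge1}\frac{(is)^\ell}{\ell!}
D^\ell\eta(u)[\varphi,\dots,\varphi]
$$
and expand around $z=\chi=0$ and $\eta(u)$. The coefficients of the expansion
are holomorphic in $\eta(u)$. Every term contains a factor $z_j\chi_k$ coming
from the two arguments of $B$. A term involving $D^\ell\eta$ contains, in
addition, at least $\ell$ factors $\varphi$, each of degree at least one in $z$
and at least one in $\chi$. Hence a term of bidegree $(a,b)$ involves only
$D^\ell\eta$ with $\ell\le m-1$, and only $\varphi_{a'b'}$ with $a'<a$ and
$b'<b$. Induction on $m$ proves \eqref{count}.
\end{proof}

\subsection{Solving for the data}

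Fix $r>0$. For $s=0,1,2,3$ let $\mathcal B_s$ be the space of series
$h=\sum h_k$ in $u$, with $h_k$ homogeneous of degree $k$, such that
$$
\|h\|_s=\sum_k(1+k)^sr^k|h_k|<\infty.
$$
By \eqref{bomb}, each $\mathcal B_s$ is a Banach algebra of convergent series,
and differentiation is bounded from $\mathcal B_s$ to $\mathcal B_{s-1}$. We use
the same notation for series with values in a finite-dimensional space.

Let $\mathbf Y$ be the real Banach space of data with
$$
p,q\in\mathcal B_3,\qquad c\in\mathcal B_2,
$$
and put $\mathbf Y'=\mathbf Y\cap Y'$. Let $\mathbf T$ be the real Banach space
of the tuples of components
$$
\Psi_{11},\Psi_{21}\in\mathcal B_2,\qquad\Psi_{22},\Psi_{32}\in\mathcal B_1,
\qquad\Psi_{33}\in\mathcal B_0
$$
of series $\Psi\in\Pp$.

By Lemma~\ref{lem:split}, for each $\Psi\in\Pp$ there is a unique $E\Psi\in Y'$
with $\Psi-L_0E\Psi\in\N$. The linear map $E$ preserves weights and depends only
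on the five components above. Moreover,
\begin{equation}\label{E}
EL_0=\id\ \text{ on }Y',\qquad E\Psi=0\iff\Psi\in\N.
\end{equation}

\begin{lem}\label{lem:bounded}
The operator $E\colon\mathbf T\to\mathbf Y'$ is bounded.
\end{lem}

\begin{proof}
The norms are sums over the weights, and each weight contributes a
finite-dimensional space. So it suffices to find a uniform bound for
homogeneous $\Psi$ of weight $m>4n^2+2$. Write $E\Psi=(p,q,c)$. On polynomials
of a fixed degree in $u$, the norm $|\cdot|$ is proportional to the Fischer
norm. Hence orthogonal projections do not increase it.

Let $m=2k+1$. By \eqref{triang} and the first normalization condition,
$2\De^2Q(z,\bar p)$ is an orthogonal projection of $\Psi_{32}-i\De\Psi_{21}$.
Lemma~\ref{lem:vector} gives
$$
k^3|p|\le C\big(k|\Psi_{32}|+k^2|\Psi_{21}|\big).
$$

Let $m=2k$. In the same way, $\frac23\De^3q$ is an orthogonal projection of
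$2\Psi_{33}+\De^2\Psi_{11}$, and Lemma~\ref{lem:free} gives
$$
k^3|q|\le C\big(|\Psi_{33}|+k^2|\Psi_{11}|\big).
$$
In this weight $Y_1$ consists of the triples $(0,0,c)$. So the second
normalization condition says that $2\De Q(cz,\bar z)$ is an orthogonal
projection of $\De^2q-\De\Psi_{11}+i\Psi_{22}$. By Lemma~\ref{lem:vector},
$$
k^2|c|\le C\big(k^3|q|+k^2|\Psi_{11}|+k|\Psi_{22}|\big).
$$

All degrees in $u$ that occur here lie between $k-3$ and $k$. The three
inequalities therefore give $\|E\Psi\|_{\mathbf Y}\le C_r\|\Psi\|_{\mathbf T}$,
with $C_r$ independent of $m$.
\end{proof}

\begin{thm}\label{thm:main}
Let $Q$ be nondegenerate and let $\Phi\in\F$ be convergent. Then every formal
map $H\in\G$ with $H^*\Phi\in\N$ converges.

Consequently, every real-analytic generic submanifold of $\C^{n+d}$, at every
point where its Levi form is nondegenerate, is locally biholomorphic to a
real-analytic manifold in normal form.
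\end{thm}

\begin{proof}
Consider the holomorphic functions of $\eta$ that occur in $\Pi_{11}$,
$\Pi_{21}$, $\Pi_{22}$, $\Pi_{32}$ and $\Pi_{33}$. There are finitely many.
Choose $r$ so small that their Taylor series converge absolutely on the polydisc
of radius $8r$.

The map $(\eps,y)\mapsto\eta$ is real affine and continuous from
$\R\times\mathbf Y$ to $\mathcal B_2$. At $(\eps,y)=(0,0)$ the only nonzero
entries of $\eta$ are the $u_j$, which have norm $4r$. So, for $(\eps,y)$ near
the origin, we can substitute $\eta$ into these series in the Banach algebra
$\mathcal B_2$, and the results depend analytically on $(\eps,y)$. Since
$D^\ell\eta\in\mathcal B_{2-\ell}$, formula \eqref{count} shows that
$\Psi_{ab}\in\mathcal B_{3-\min(a,b)}$ for the five components in question.
Thus these components of $H_{\eps,y}^*\Phi_\eps$ define a real-analytic map
$$
\mathcal R\colon\R\times\mathbf Y\to\mathbf T
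$$
near the origin, with $\mathcal R(0,0)=0$.

We compute its derivative in $y$. Let $y$ be polynomial, and let
$(\dot f,\dot g)$ be the derivative of $H_{0,ty}$ at $t=0$. This pair has data
$y$. Differentiating the equation of $H_{0,ty}^{-1}(M_0)$ shows that the
derivative of $H_{0,ty}^*0$ at $t=0$ is $-L(\dot f,\dot g)$. This series lies in
$\Pp$, so it equals $-L_0y$ by \eqref{partial}. Polynomials are dense in
$\mathbf Y$. Hence $\partial_y\mathcal R(0,0)$ is given by the five components
of $-L_0$.

Now let $H$ be the formal normalization of $\Phi$ with parameter
$\sigma\in\mathfrak a$. Put $\sigma_\eps=\sum_m\eps^{m-2}\sigma^{(m)}$. This is
a finite sum, and $\sigma_0=0$. Consider the map
$$
\mathcal E(\eps,y')=E\,\mathcal R(\eps,\sigma_\eps+y'),\qquad y'\in\mathbf Y'.
$$
By Lemma~\ref{lem:bounded} it is analytic near the origin, with values in
$\mathbf Y'$. We have $\mathcal E(0,0)=0$, and
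$\partial_{y'}\mathcal E(0,0)=-\id$ by \eqref{E}. The implicit function theorem
gives a small $\eps\ne0$ and a small $y'\in\mathbf Y'$ with
$\mathcal E(\eps,y')=0$. By \eqref{E}, the convergent map
$H_{\eps,\sigma_\eps+y'}$ is a normalization of $\Phi_\eps$ with parameter
$\sigma_\eps$.

Let $\delta_\eps(z,w)=(\eps z,\eps^2w)$. Conjugation by $\delta_\eps$ multiplies
the parts of weight $m$ by $\eps^{m-2}$, and the spaces $\N$, $Y'$ and
$\mathfrak a$ are graded. So $\delta_\eps^{-1}H\delta_\eps$ is also a
normalization of $\Phi_\eps$ with parameter $\sigma_\eps$. By
Theorem~\ref{thm:formal} the two maps coincide, and therefore $H$ converges.
\end{proof}

By a normal form of a germ $M$ we mean any $M_\Psi$, with $\Psi\in\N$, that is
formally equivalent to $M$.

\begin{cor}\label{cor:equiv}
Let $M$ be a real-analytic germ with nondegenerate Levi form $Q$. All normal
forms of $M$ are real-analytic and biholomorphic to $M$. They form a family
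parametrized by $\mathfrak a$ and by the linear automorphisms of the quadric.
Two such germs are biholomorphic if and only if they have a common normal form.
\end{cor}

\begin{proof}
We may take $M=M_\Phi$. A formal equivalence $M_\Psi\to M$ has the form
$\ell\circ H$, with $\ell$ a linear automorphism of $M_0$ and $H\in\G$. If
$\Psi\in\N$, then $H$ is a normalization of the real-analytic manifold
$\ell^{-1}(M)$. It is determined by its parameter, by
Theorem~\ref{thm:formal}, and it converges by Theorem~\ref{thm:main}. The last
claim follows.
\end{proof}

\begin{rem}
Composing a formal equivalence of two real-analytic germs with a normalization
gives another normalization, up to a linear map. So all such equivalences
converge, which is a known result \cite{BER}. Theorem~\ref{thm:main} does not
follow from that result, since the normal form is not known beforehand to be
real-analytic.
\end{rem}

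\begin{rem}
Each normalization singles out the real-analytic $d$-dimensional submanifold
$\Ga=H(\{z=0,\ v=0\})$, which is transversal to the complex tangent spaces.
These submanifolds play the role of the chains through the reference point.
They need not solve the overdetermined system $\Psi_{32}=i\De\Psi_{21}$. Only
the orthogonal projection of that system onto the range of its linearization is
imposed.
\end{rem}

\section{The extreme codimensions}

\subsection{Hypersurfaces}

Let $d=1$ and $Q=n^{-1/2}\sum\pm|z_a|^2$. Then $\De=Q\,\partial/\partial u$, and
the adjoint of multiplication by $Q$ is a multiple of the Chern--Moser trace
$\tr$. The map $K$ is bijective, so $\Phi\in\Pp$ means that
$\Phi_{a0}=0$ for all $a$ and $\Phi_{a1}=0$ for $a\ge2$.

By \eqref{triang}, the second normalization condition becomes
$$
\tr\big(Q\,\partial_u\Phi_{11}-i\Phi_{22}\big)=0.
$$
Its imaginary part gives $\tr\Phi_{22}=0$. Its real part gives
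$\partial_u\Phi_{11}=0$, because $h\mapsto\tr(Qh)$ is injective. Since $\Phi$
has weight at least $3$, this means $\Phi_{11}=0$. The third condition now holds
trivially, and the first one reads $\tr^2\Phi_{32}=0$ and $\tr^3\Phi_{33}=0$.
Thus $\N$ is exactly the space of normal forms of \cite{CM}.

\subsection{Free CR distributions}

Let $d=n^2$ with $n>1$, and index the components of $\Phi$ by pairs $i\bar j$.
In weight $3$, a partially normal series is determined by
$$
\Phi_{21}^{i\bar j}=\sum\Phi^{i\bar j}_{rs\bar t}\,z_rz_s\bar z_t,
$$
with coefficients symmetric in $r$ and $s$. The condition $\kappa\Phi_{21}=0$
says that the trace over $\bar j,\bar t$ vanishes. In this weight $p$ is linear,
and the third normalization condition makes $\Phi_{21}$ orthogonal to all
$\De Q(z,\bar p)$. This says that the trace over $i,r$ vanishes. So the leading
term of the normal form is a totally trace-free tensor, of the same algebraic
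type as the fundamental invariant in \cite[Theorem 2]{SS}.

By \cite[Theorem 1]{SS}, a local diffeomorphism of free CR manifolds that
preserves the distributions is CR or conjugate CR. Hence the normal form also
classifies the underlying real distributions.

\begin{cor}
Let $M$ and $M'$ be real-analytic germs of CR dimension $n>1$ and codimension
$n^2$, with nondegenerate Levi forms. Their distributions are equivalent under a
smooth diffeomorphism if and only if $M$ has a common normal form with $M'$ or
with the complex conjugate of $M'$.
\end{cor}

\begin{proof}
The Taylor series of a smooth CR diffeomorphism is a formal equivalence. Now
apply Corollary~\ref{cor:equiv}.
\end{proof}

\subsection{Concluding remarks}

The proof of Theorem~\ref{thm:main} uses the normalization conditions only
through the splitting in Lemma~\ref{lem:split} and the bound in
Lemma~\ref{lem:bounded}. So, in any finite number of weights, the conditions on
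the five components may be replaced by others that define a complement of
$L_0(Y)$ in $\Pp$, without affecting convergence. The proof also needs no
description of $\mathfrak a$. In particular it covers the exceptional quadrics,
whose automorphisms are not determined by their $2$-jets \cite{GM,B26}.

We close with an example in which the Levi type is not constant. Consider the
submanifold of $\C^4$ given by
$$
v_1=|z_1|^2+u_1|z_2|^2,\qquad v_2=z_1\bar z_2+z_2\bar z_1.
$$
At the point with $z=0$ and $w=u$, the Levi form in the conormal direction
$(\xi_1,\xi_2)$ has determinant $u_1\xi_1^2-\xi_2^2$. The manifold is therefore
hyperbolic there for $u_1>0$, elliptic for $u_1<0$, and parabolic at the origin.
No neighbourhood of the origin has constant Levi type, so none carries a regular
Cartan geometry modelled on a single quadric. The Levi form is nevertheless
nondegenerate at the origin. By Theorem~\ref{thm:main}, this manifold has a
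convergent normal form there, and so does every real-analytic perturbation of it
by terms of weight at least $3$.

\begin{thebibliography}{99}

\bibitem{BER} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild,
\emph{Convergence and finite determination of formal CR mappings},
J. Amer. Math. Soc. 13 (2000), 697--723.

\bibitem{BBEM} B. Beauzamy, E. Bombieri, P. Enflo, H. L. Montgomery,
\emph{Products of polynomials in many variables},
J. Number Theory 36 (1990), 219--245.

\bibitem{B89} V. K. Beloshapka,
\emph{Finite-dimensionality of the group of automorphisms of a real-analytic
surface}, Math. USSR-Izv. 32 (1989), 443--448.

\bibitem{B90} V. K. Beloshapka,
\emph{Construction of the normal form of the equation of a surface of high
codimension}, Math. Notes 48 (1990), 721--725.

\bibitem{B26} V. K. Beloshapka,
\emph{On exceptional CR-quadrics: further developments}, arXiv:2609.08501.

\bibitem{CM} S. S. Chern, J. K. Moser,
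\emph{Real hypersurfaces in complex manifolds},
Acta Math. 133 (1974), 219--271.

\bibitem{DN} A. Douglis, L. Nirenberg,
\emph{Interior estimates for elliptic systems of partial differential
equations}, Comm. Pure Appl. Math. 8 (1955), 503--538.

\bibitem{ES} V. V. Ezhov, G. Schmalz,
\emph{Normal form and two-dimensional chains of an elliptic CR manifold in
$\C^4$}, J. Geom. Anal. 6 (1996), 495--529.

\bibitem{GM} J. Gregorovi\v c, F. Meylan,
\emph{Construction of counterexamples to the 2-jet determination Chern--Moser
theorem in higher codimension}, Math. Res. Lett. 29 (2022); arXiv:2010.10220.

\bibitem{LS} B. Lamel, L. Stolovitch,
\emph{Convergence of the Chern--Moser--Beloshapka normal forms},
J. Reine Angew. Math. 765 (2020), 205--247.

\bibitem{Lo} A. V. Loboda,
\emph{Real-analytic generic manifolds of codimension 2 in $\C^4$ and their
biholomorphic mappings}, Math. USSR-Izv. 33 (1989), 295--315.

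\bibitem{OSV} P. J. Olver, M. Sabzevari, F. Valiquette,
\emph{Convergence of normal form power series for infinite-dimensional Lie
pseudo-group actions}, preprint, 2025.

\bibitem{SS} G. Schmalz, J. Slov\'ak,
\emph{Free CR distributions}, Cent. Eur. J. Math. 10 (2012), 1896--1913.

\bibitem{St} L. Stolovitch,
\emph{Big denominators and analytic normal forms}, with an appendix by
M. Zhitomirskii, J. Reine Angew. Math. 710 (2016), 205--249.

\end{thebibliography}

\end{document}
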